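\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{\sc Theorem.}[section]
\newtheorem{lemma}[theorem]{\sc Lemma.}
\newtheorem{remark}[theorem]{\sc Remark.}
\numberwithin{equation}{section}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\nabs}{\nabla_{\!s}}
\newcommand{\mat}[1]{\underline{\underline{#1}}\rule{0pt}{0pt}}
\newcommand{\Pm}{\mat{\mathcal P}}
\newcommand{\Am}{\mat A}
\newcommand{\dt}{\;{\rm d}t}
\def\epsilon{\varepsilon}

\begin{document}
\title{Finite-time singularities for the incompressible\\ Stokes equations on
an evolving surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an inextensible viscous membrane that moves under bending forces
against an ambient friction, with inertia neglected. We prove that smooth
solutions of this model can break down in finite time, and that the breakdown
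is stable under perturbations without any symmetry. For every genus and all
positive material parameters we find an open set of smooth immersed initial
surfaces with finite lifespan. Their bending energy is arbitrarily close to
the Li--Yau bound, and weak solutions that obey the energy inequality cannot
keep the topology of the initial surface either. The proof combines a pressure
estimate that is uniform on degenerating surfaces with the fact that a square
integrable viscous stress cannot keep a thin neck twisted.
\end{abstract}

\section{Introduction} \label{sec:1}

The subject of this paper is a closed oriented surface $\Gamma$ in $\bR^3$ that
consists of an incompressible viscous fluid and is moved by its own bending
forces. Its velocity $\vec u$ and normal velocity $\mathcal V$ obey
\begin{equation} \label{eq:model}
\beta\,\vec u - \nabs\cdot\mat\sigma = \alpha\,f_\Gamma\,\vec\nu,\qquad
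\nabs\cdot\vec u = 0,\qquad \mathcal V = \vec u\cdot\vec\nu .
\end{equation}
Here $\vec\nu$ is a unit normal, $\beta>0$ is a friction coefficient and
$\alpha>0$ is the bending rigidity. The stress
\begin{equation*}
\mat\sigma = 2\,\mu\,\mat D_s(\vec u) - p\,\Pm,\qquad
\mat D_s(\vec u) = \tfrac12\,\Pm\,(\nabs\vec u + (\nabs\vec u)^T)\,\Pm,
\end{equation*}
involves the surface viscosity $\mu\ge0$, the pressure $p$ and the tangential
projection $\Pm$. With $\varkappa=-\nabs\cdot\vec\nu$ the mean curvature, the
bending energy and the associated force are
\begin{equation*}
E(\Gamma) = \tfrac12\int_\Gamma \varkappa^2,\qquad
f_\Gamma = -\Delta_s\varkappa - \varkappa\,|\nabs\vec\nu|^2
+ \tfrac12\,\varkappa^3 .
\end{equation*}

The Navier--Stokes equations on a freely evolving surface were derived in
\cite{HuZE07,JankuhnOR18}, and a parametric finite element method for them is
proposed by Garcke and N\"urnberg in \cite{GarckeN25}. The system
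\eqref{eq:model} is their model for zero density, with the Brinkman term of
\cite[Remark~2.1]{GarckeN25}. Inertia-free models of this type are used to
simulate lipid membranes, see e.g.\ \cite{TorresMA19,IgelPV26}. Local
well-posedness has been shown in \cite{WangZZ12,AbelsLP26} for the model with
inertia, and in \cite{KohneL18} for a membrane coupled to a bulk Stokes fluid.
These results leave open whether a smooth membrane stays smooth. Viscosity
opposes the flow of material that is needed to close a neck, and so one might
hope that it does.

For the Willmore flow, which has neither viscosity nor a local constraint,
spheres with $E\le16\pi$ exist globally by \cite{KuwertS04}. The value $16\pi$
is the energy of two round spheres, and by \cite{LiY82} all surfaces with less
energy are embedded. Above it, singularities were computed in
\cite{MayerS02}, and \cite{Blatt09} proves that they occur in finite or
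infinite time. Finite-time pinch-off for surface diffusion has recently been
obtained in \cite{Wheeler26}.

The main result of this paper is that \eqref{eq:model} develops singularities
in finite time, for an open set of initial data. Take two round spheres that
cross transversally. We show that {\em every} connected surface of a given
genus that is close to their union, in the sense of area measures and in
energy, has a short lifespan, see Theorem~\ref{thm:main}. Such surfaces exist,
because a sheet can be turned through any angle at almost no cost, if the
turning is spread over many length scales. The two spheres can therefore be
joined by thin twisted necks. The energy identity keeps the solution close to
the two spheres and provides a time at which the viscous stress is bounded in
$L^2$. We then prove that no surface can be in balance under these conditions.

The strategy of deducing finite-time blow-up from a neck analysis at well
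chosen times is known for harmonic and biharmonic map flows, see
\cite{QingT97,ChenL14,LiuY15}. Necks of exact Willmore surfaces are analysed in
\cite{BernardR14,LaurainR18,LiY23}, where one also finds the role played by
conservation laws and Pohozaev identities. Our Lemma~\ref{lem:neck} is inspired
by these works, and Lemma~\ref{lem:reg} adapts the integral estimates of
\cite{KuwertS01}. Two difficulties are specific to fluid membranes. The
dissipation controls only the stress and not its divergence. Moreover, it does
not control the pressure, and the usual inf-sup estimate depends on the
geometry of $\Gamma$, which degenerates.

Let us also state what is not proved. We do not treat inertia, the case
$\beta=0$, or a volume constraint. Our initial surfaces are immersed and have
self-intersections. Finally, we do not determine the profile or the rate of the
first singularity.

The paper is organized as follows. Section~\ref{sec:gov} fixes the notation,
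and Section~\ref{sec:weak} contains the weak formulation and the main results.
After some geometric preliminaries in Section~\ref{sec:geo}, we estimate the
pressure in Section~\ref{sec:p} and analyse necks in Section~\ref{sec:neck}.
The proof of the singularity theorem is completed in Section~\ref{sec:proof}.
Local existence is shown in an appendix.

\section{Governing equations} \label{sec:gov}

By a {\em surface} $\Gamma$ we mean an immersion $\vec X:\Sigma\to\bR^3$ of
class $H^4$, and hence $C^2$, of a closed, connected and oriented two-manifold
$\Sigma$. Functions on $\Gamma$ are functions on $\Sigma$, and integrals are
taken with respect to the induced area. For $B\subset\bR^3$ we write
$\Gamma\cap B$ for $\vec X^{-1}(B)$, and $|\Gamma\cap B|$ for its area. Balls
are denoted by $B_r(\vec y)$, with $B_r=B_r(\vec 0)$, and $\vec x$ is the
position vector. We let $\Am=-\nabs\vec\nu$, so that
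$\varkappa=\operatorname{tr}\Am$. After dividing \eqref{eq:model} by $\alpha$,
we may and do assume that $\alpha=1$.

The first variation of $E$ in the direction of a vector field $\vec\xi$ is
\begin{equation} \label{eq:dE}
\delta E(\vec\xi) = \int_\Gamma \varkappa\,\vec\nu\cdot\Delta_s\vec\xi
- 2\,\varkappa\,\Am:\nabs\vec\xi + \tfrac12\,\varkappa^2\,\nabs\cdot\vec\xi
= -\int_\Gamma f_\Gamma\,\vec\xi\cdot\vec\nu .
\end{equation}
The last expression makes sense for all $\vec\xi\in L^2$ and vanishes for
tangential fields. Inserting $\vec\xi=\chi\,\vec x$, and using
$\Delta_s\vec x=\varkappa\,\vec\nu$, we obtain
\begin{equation} \label{eq:poh}
\delta E(\chi\,\vec x) = \int_\Gamma
\varkappa\,(\vec x\cdot\vec\nu)\,\Delta_s\chi
- 2\,\varkappa\,(\Am\,\nabs\chi)\cdot\vec x
+ \tfrac12\,\varkappa^2\,\nabs\chi\cdot\vec x .
\end{equation}
Only derivatives of $\chi$ appear, since $E$ is invariant under dilations.

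\section{Weak formulation and main results} \label{sec:weak}

Let $\vec F$, $\mat\tau$ and $p$ be square integrable on $\Gamma$, where
$\mat\tau$ is a symmetric tangential tensor. We say that they {\em balance}
$\Gamma$ if, with $\mat\sigma=\mat\tau-p\,\Pm$,
\begin{equation} \label{eq:bal}
\int_\Gamma \vec F\cdot\vec\xi + \mat\sigma:\nabs\vec\xi
\;+\; \delta E(\vec\xi) = 0
\qquad\forall\ \vec\xi\in[H^1(\Gamma)]^3 .
\end{equation}
The first equation in \eqref{eq:model} is \eqref{eq:bal} with
$\vec F=\beta\,\vec u$ and $\mat\tau=2\,\mu\,\mat D_s(\vec u)$. Choosing normal
test fields in \eqref{eq:bal} gives
\begin{equation} \label{eq:normal}
\Delta_s\varkappa = -\varkappa\,|\Am|^2+\tfrac12\,\varkappa^3
-\vec F\cdot\vec\nu+\mat\sigma:\Am .
\end{equation}

A {\em dissipative solution} on $[0,T]$ with initial surface $\Gamma_0$
consists, for almost all $t$, of a surface $\Gamma(t)$ of the same genus as
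$\Gamma_0$, together with $\vec u$ and $p$, such that $\beta\,\vec u$,
$2\,\mu\,\mat D_s(\vec u)$ and $p$ balance $\Gamma(t)$. In addition, for almost
all $t$ we require that
\begin{subequations}
\begin{align}
&\int_{\Gamma(t)}\phi-\int_{\Gamma_0}\phi
= \int_0^t\int_{\Gamma(t')}\nabla\phi\cdot\vec u\dt'
\qquad\forall\ \phi\in C^1_b(\bR^3), \label{eq:transport}\\
&E(\Gamma(t))+\int_0^t\mathcal D\dt'\le E(\Gamma_0),\qquad
\mathcal D=\int_{\Gamma}\beta\,|\vec u|^2+2\,\mu\,|\mat D_s(\vec u)|^2 .
\label{eq:energy}
\end{align}
\end{subequations}
Here \eqref{eq:transport} is a weak form of the last two equations in
\eqref{eq:model}. No continuity in time of the parameterization is assumed, and
no bound on $p$.

A {\em strong solution} of \eqref{eq:model} is one that, locally in time, is a
normal graph over a smooth surface, with a height function in
$C(H^6)\cap C^1(H^2)$. Strong solutions are dissipative. Indeed,
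\eqref{eq:transport} is the transport theorem, and \eqref{eq:energy} follows,
with equality, on testing with $\vec u$.

From now on we fix a genus $g\ge0$ and two round spheres $S_1$, $S_2$ that
intersect transversally. Their total energy is $16\pi$. We set
\begin{equation*}
d(\Gamma)=\sup\left\{\Bigl|\int_\Gamma\phi-\int_{S_1}\phi-\int_{S_2}\phi\Bigr|
: \phi\in C^1(\bR^3),\ |\phi|\le1,\ |\nabla\phi|\le1\right\}.
\end{equation*}

\begin{theorem} \label{thm:main}
Let $\beta>0$, $\mu\ge0$ and $T>0$. Then there exists an $\epsilon>0$ with the
following properties.
\begin{itemize}
\item[\rm(i)] If $\Gamma_0$ is a surface of genus $g$ with
\begin{equation} \label{eq:data}
d(\Gamma_0)<\epsilon\qquad\text{and}\qquad E(\Gamma_0)<16\pi+\epsilon,
\end{equation}
then \eqref{eq:model} has no dissipative solution on $[0,T]$ that starts from
$\Gamma_0$.
\item[\rm(ii)] The smooth surfaces of genus $g$ that satisfy \eqref{eq:data}
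form a nonempty set that is open in the $C^2$--topology. If $\mu>0$, each of
them is the initial value of a strong solution, and every such solution breaks
down no later than at time $T$.
\end{itemize}
\end{theorem}

The theorem is a consequence of the following stationary result.

\begin{theorem} \label{thm:static}
Let $(\Gamma_n)$ be surfaces of genus $g$ with
\begin{equation} \label{eq:A}
d(\Gamma_n)\to0\qquad\text{and}\qquad\limsup_{n\to\infty}E(\Gamma_n)\le16\pi .
\end{equation}
If $\vec F_n$, $\mat\tau_n$ and $p_n$ balance $\Gamma_n$, then
$\|\vec F_n\|_{L^2(\Gamma_n)}+\|\mat\tau_n\|_{L^2(\Gamma_n)}\to\infty$.
\end{theorem}

\begin{remark}
The constitutive law enters the proof of Theorem~\ref{thm:main}\,{\rm(i)} only
through the fact that $\mathcal D$ controls $\vec u$, $\vec F$ and $\mat\tau$
in $L^2$. The result therefore also holds for variable viscosities and friction
coefficients, provided that both are bounded and the friction is bounded away
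from zero.
\end{remark}

\section{Geometric preliminaries} \label{sec:geo}

Throughout Sections~\ref{sec:geo}--\ref{sec:neck} we assume \eqref{eq:A}. We
pass to subsequences without relabelling, and often omit the index $n$. The
positive constants $c$ and $C$ do not depend on $n$.

We recall from \cite[\S1]{Simon93} the monotonicity inequality
\begin{equation} \label{eq:mono}
\frac{|\Gamma\cap B_r(\vec y)|}{r^2}\le
(1+\delta)\,\frac{|\Gamma\cap B_R(\vec y)|}{R^2}
+\frac C\delta\int_{\Gamma\cap B_R(\vec y)}\varkappa^2,
\qquad r\le R,\ \delta\in(0,1],
\end{equation}
and the bound $(\operatorname{diam}\Gamma)^2\le C\,|\Gamma|\,E(\Gamma)$.
Together with the Gauss--Bonnet theorem they show that the $\Gamma_n$ lie in a
fixed ball, and that
\begin{equation} \label{eq:bounds}
|\Gamma_n\cap B_r(\vec y)|\le C\,r^2\quad\forall\ \vec y,\,r,\qquad
\int_{\Gamma_n}|\Am|^2\le C .
\end{equation}
By Allard's compactness theorem \cite{Allard72}, $\Gamma_n\to S_1+S_2$ as
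varifolds. The integral of $\varkappa^2$ over any open set is lower
semicontinuous, and by \eqref{eq:A} no energy is lost in the limit. Hence
\begin{equation} \label{eq:noconc}
\lim_{r\to0}\ \limsup_{n\to\infty}\ \sup_{\vec y}
\int_{\Gamma_n\cap B_r(\vec y)}\varkappa^2=0 .
\end{equation}
The full curvature $|\Am|^2$, in contrast, may concentrate. We call the
push-forward of $|\Am|^2$ times area the {\em curvature measure} of a surface.

\begin{lemma} \label{lem:cross}
For large $n$, the surface $\Gamma_n$ is not embedded.
\end{lemma}
\begin{proof}
It suffices to find a subsequence with this property. Let the curvature
measures converge, and choose a point of $S_1\cap S_2$ that is not an atom of
their limit. We dilate about this point by factors that tend to infinity
sufficiently slowly. The resulting surfaces, still called $\Gamma_n$, converge
as varifolds to the sum of two transversal planes $T_1$, $T_2$ through the
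origin, and $\int_{\Gamma_n\cap B_2}|\Am|^2\to0$. By the coarea formula there
are $r_n\in(1,2)$ such that $\Gamma_n$ meets $\partial B_{r_n}$ transversally,
in closed curves of total length at most $C$, along which the integral of
$|\Am|$ tends to zero.

Let $\vec\nu_i$ be a unit normal of $T_i$, and let $\theta>0$ be small. Choose
a smooth $\varphi\ge0$ that equals one near $0$ and vanishes on
$[\theta,\infty)$, and set
$\psi_i=\varphi(|\vec\nu\times\vec\nu_i|)\,\varphi(|\vec x\cdot\vec\nu_i|)$.
The varifold convergence and the decay of $\Am$ imply that
\[
\int_{\Gamma_n\cap B_{r_n}}\nabs\cdot(\psi_i\,\Pm\,\vec x)
=\int_{\Gamma_n\cap B_{r_n}}\psi_i\,(2+\varkappa\,\vec x\cdot\vec\nu)
+\nabs\psi_i\cdot\vec x=2\pi r_n^2+o(1).
\]
By the divergence theorem, one of the boundary curves, say $\gamma_i$, contains
a point with $\psi_i>0$. Along the whole of $\gamma_i$ we then have
$|\vec\nu\times\vec\nu_i|\le2\theta$, and consequently
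$|\vec x\cdot\vec\nu_i|\le C\theta$. The tangent of $\gamma_i$ is orthogonal to
$\vec x$ and almost orthogonal to $\vec\nu_i$. So $\gamma_i$ winds
monotonically around the axis $\bR\,\vec\nu_i$, inside a thin band about the
great circle $T_i\cap\partial B_{r_n}$. Hence $\gamma_1$ separates the two caps
outside of its band, and $\gamma_2$ visits both caps. The two curves thus meet,
and at the intersection point their tangent planes differ.
\end{proof}

In what follows $\epsilon_0>0$ is a small constant that depends only on the
constants in \eqref{eq:bounds}. We denote the unit disc by $\bD$.

\begin{lemma} \label{lem:chart}
Let $q\in\Sigma$ and $\int_{\Gamma\cap B_r(\vec X(q))}|\Am|^2\le2\epsilon_0$.
Then there is a conformal chart $\bD\to U(q,r)\subset\Gamma\cap B_r(\vec X(q))$
with $0\mapsto q$, in which the metric is $r^2e^{2\varphi}$ times the Euclidean
one, and
\[
\|\varphi\|_{L^\infty(\bD)}+\|\nabla\varphi\|_{L^2(\bD)}\le C .
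\]
\end{lemma}
\begin{proof}
By scaling and approximation we may assume that $r=1$, $\vec X(q)=\vec0$ and
that $\Gamma$ is smooth. We use two known results. First, under the area bound
in \eqref{eq:bounds} and the present smallness assumption, there is an
$s\in(\frac14,\frac12)$ such that $\Gamma\cap\overline{B_s}$ is a disjoint
union of closed discs with boundaries on $\partial B_s$, see
\cite[Lemma~2.1]{Simon93}, and \cite{KuwertMS14} for immersions. Second, the
logarithmic conformal factor of a conformally immersed disc with small
$\int|\Am|^2$ has the form $\varphi_0+h$, where $h$ is harmonic and
$\|\varphi_0\|_{L^\infty}+\|\nabla\varphi_0\|_{L^2}\le C$, see
\cite{MullerS95} and \cite[Chapter~5]{Helein02}.

Apply this to a Riemann map from $\bD$ onto the disc that contains $q$, with
$0\mapsto q$. The area bound gives $\int_\bD e^{2h}\le C$, and so $h\le C$ on
$\frac34\bD$. Let $\Phi$ be holomorphic with $|\Phi'|=e^h$. In the flat metric
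defined by $e^{2h}$, the origin has distance at least $c$ from $\partial\bD$.
Hence a branch of $\Phi^{-1}$ maps the disc of radius $c$ about $\Phi(0)$ into
$\bD$, and the Schwarz lemma yields $h(0)\ge-C$. Harnack's inequality now
bounds $h$ and $\nabla h$ on $\frac12\bD$, and we restrict the chart to this
disc.
\end{proof}

In particular, $U(q,r)$ has area comparable to $r^2$ and contains the intrinsic
ball of radius $c\,r$ about $q$.

\section{The pressure} \label{sec:p}

We prove Theorem~\ref{thm:static} by contradiction. In this section and the
next we therefore assume that $\vec F_n$, $\mat\tau_n$ and $p_n$ balance
$\Gamma_n$, and that
\begin{equation} \label{eq:B}
\|\vec F_n\|_{L^2(\Gamma_n)}+\|\mat\tau_n\|_{L^2(\Gamma_n)}\le C .
\end{equation}
Note that $\Gamma/r$ is balanced by $r^3\vec F$, $r^2\mat\tau$ and $r^2p$. The
$L^2$--norms of the first two are $r^2\|\vec F\|_{L^2(\Gamma)}$ and
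$r\,\|\mat\tau\|_{L^2(\Gamma)}$.

\begin{lemma} \label{lem:osc}
In the situation of Lemma~\ref{lem:chart} let $r\le1$, and let $\bar p(q,r)$ be
the mean value of $p$ over $U(q,r)$. Then
\begin{equation} \label{eq:osc}
\|p-\bar p(q,r)\|_{L^{3/2}(U(q,r))}\le C\,r^{1/3}.
\end{equation}
\end{lemma}
\begin{proof}
First let $r=1$, and let $\eta\in L^3(U)$ have mean value zero. There exists a
field $Y\in[W^{1,3}_0(\bD)]^2$ with $\operatorname{div}Y=e^{2\varphi}\eta$ and
$\|Y\|_{L^\infty}+\|\nabla Y\|_{L^3}\le C\,\|\eta\|_{L^3}$. The tangential
field $\vec\xi=e^{-2\varphi}\,(Y_1\,\partial_1\vec X+Y_2\,\partial_2\vec X)$,
extended by zero, satisfies $\nabs\cdot\vec\xi=\eta$. Since
$|\nabla^2\vec X|\le C\,(|\nabla\varphi|+|\Am|)$, we also have
$\|\vec\xi\|_{H^1}\le C\,\|\eta\|_{L^3}$. As $\delta E(\vec\xi)=0$, it follows
from \eqref{eq:bal} that
\[
\Bigl|\int_U p\,\eta\Bigr|\le
C\,(\|\vec F\|_{L^2}+\|\mat\tau\|_{L^2})\,\|\eta\|_{L^3}.
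\]
Duality and scaling give \eqref{eq:osc}.
\end{proof}

The mean values cannot be estimated locally. We bound them by connecting each
chart to a much larger one, along a path that avoids the necks.

\begin{lemma} \label{lem:p}
For all $\vec y\in\bR^3$ and $r\le1$ it holds that
\begin{equation} \label{eq:morrey}
\|\mat\sigma\|_{L^{3/2}(\Gamma\cap B_r(\vec y))}\le C\,r^{1/3}.
\end{equation}
\end{lemma}
\begin{proof}
Call $(q,r)$ admissible if $r\le1$ and
$\int_{\Gamma\cap B_r(\vec X(q))}|\Am|^2\le\epsilon_0$. Let $N_n$ be the
supremum of $r\,|\bar p(q,r)|$ over all admissible pairs. It is finite because
$p_n\in L^2$. We claim that $N_n\le C$.

Otherwise $N_n\to\infty$ along a subsequence. Choose admissible $(q_n,r_n)$
such that $P_n=r_n\,\bar p(q_n,r_n)$ satisfies $|P_n|\ge\frac12N_n$, and
consider $\widetilde\Gamma_n=(\Gamma_n-\vec X(q_n))/r_n$. Let the curvature
measures of $\widetilde\Gamma_n$ converge to the finite measure $\mathfrak m$,
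and let $Z$ be the finite set of its atoms of mass at least $2\epsilon_0$. Then
$Z\cap B_1=\emptyset$. Fix $R\ge8$ so large that
$\mathfrak m(\bR^3\setminus B_{R/4})<\epsilon_0$, and then a small $\delta>0$.
Let $O_n$ be the connected component of
\[
\widetilde\Gamma_n\cap\Bigl(B_R\setminus
\bigcup_{\vec z\in Z}\overline{B_\delta(\vec z)}\Bigr)
\]
that contains $q_n$. There is an $r_*=r_*(R,\delta)\in(0,1)$ such that, for
large $n$, Lemma~\ref{lem:chart} applies on $\widetilde\Gamma_n$ at every point
of $O_n$ with radius $r_*$. By the area bound, $O_n$ is covered by a bounded
number of intrinsic balls with centres in $O_n$, whose radius is a small
multiple of $r_*$. The charts that belong to two intersecting balls overlap in
a set of area at least $c\,r_*^2$. Since $O_n$ is connected, \eqref{eq:osc}
yields
\begin{equation} \label{eq:chain}
\|r_n\,p-P_n\|_{L^1(O_n)}\le C(R,\delta),
\end{equation}
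where the norm is taken on $\widetilde\Gamma_n$. In the same way, the mean of
$r_n\,p$ over each of these charts is within $C(R,\delta)$ of $P_n$.

Suppose that the closure of $O_n$ does not reach $\partial B_R$. Let $\chi$
vanish within distance $2\delta$ of $Z$, equal one beyond distance $3\delta$,
and satisfy $0\le\chi\le1$ and $|\nabla\chi|\le C/\delta$. Then
$\vec\xi=\chi\,\vec x$ on $O_n$, extended by zero, is a test field on
$\widetilde\Gamma_n$. As $O_n$ contains an intrinsic ball of radius $c$ about
$q_n$, we have for $\delta$ small that
\begin{equation} \label{eq:closed}
-\int_{O_n}\varkappa\,\vec\nu\cdot\vec\xi=\int_{O_n}\nabs\cdot\vec\xi
=\int_{O_n}2\,\chi+\nabs\chi\cdot\vec x\ \ge\ c-C\,R\,\delta\ \ge\ \tfrac12\,c .
\end{equation}

If $r_n\ge c$, we may take $R$ so large that all $\widetilde\Gamma_n$ lie in
$B_{R/2}$. Then \eqref{eq:closed} holds, and $\delta E(\vec\xi)$ is bounded by
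\eqref{eq:poh}. Thus \eqref{eq:bal} bounds $\int p\,\nabs\cdot\vec\xi$, and
\eqref{eq:chain} and \eqref{eq:closed} give $|P_n|\le C$. This is a
contradiction.

If $r_n\to0$, then the left hand side of \eqref{eq:closed} tends to zero by
\eqref{eq:noconc}. So $O_n$ must reach $\partial B_R$, and we choose
$q_n'\in O_n$ close to this sphere. By the choice of $R$, the pair
$(q_n',\frac12R\,r_n)$ is admissible for large $n$. Its chart overlaps with the
small chart at $q_n'$, and so
\[
\tfrac12\,N_n\le|P_n|\le C(R,\delta)+r_n\,|\bar p(q_n',\tfrac12R\,r_n)|
\le C(R,\delta)+\tfrac14\,N_n .
\]
This is again a contradiction, which proves the claim.

Together with \eqref{eq:osc}, we now have
$\int_{U(q,\rho)}|p|^{3/2}\le C\,\rho^{1/2}$ for all admissible $(q,\rho)$. For
$q\in\Gamma\cap B_r(\vec y)$ let $\rho(q)>0$ be the largest admissible radius
that does not exceed $r$. Consider the points with
$2^{-k-1}r<\rho(q)\le2^{-k}r$. If $k\ge1$, the ball of radius $2^{1-k}r$ about
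each of them carries curvature larger than $\epsilon_0$. By \eqref{eq:bounds},
these points lie in a bounded number of balls of radius $C\,2^{-k}r$, and this
is trivially true for $k=0$. By the area bound they are covered by a bounded
number of admissible charts of radius $2^{-k-1}r$. Summing over $k$ gives
\eqref{eq:morrey} for $p$. For $\mat\tau$ it follows from \eqref{eq:B} and
H\"older's inequality.
\end{proof}

Fix a smooth radial function $\chi$ with $\chi=1$ on $B_1$ and $\chi=0$ outside
of $B_2$. Then \eqref{eq:bal}, \eqref{eq:B} and \eqref{eq:morrey} imply that
\begin{equation} \label{eq:pohsmall}
\bigl|\delta E\bigl(\chi((\vec x-\vec y)/r)\,(\vec x-\vec y)\bigr)\bigr|
\le C\,r\qquad\forall\ \vec y\in\bR^3,\ r\le\tfrac12 .
\end{equation}
This estimate holds whatever the surface looks like inside $B_r(\vec y)$.

\section{Neck analysis} \label{sec:neck}

\begin{lemma} \label{lem:reg}
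If $r\le1$ and $a^2=\int_{\Gamma\cap B_r(\vec y)}|\Am|^2\le\epsilon_0$, then
\begin{equation} \label{eq:reg}
r^2\int_{\Gamma\cap B_{r/2}(\vec y)}|\nabs\Am|^2+|\Am|^4\le C\,(a^2+r^4).
\end{equation}
\end{lemma}
\begin{proof}
Rescale $B_r(\vec y)$ to $B_1$. Afterwards $\|\vec F\|_{L^2}\le C\,r^2$ and, by
\eqref{eq:morrey}, $\|\mat\sigma\|_{L^{3/2}(\Gamma\cap B_1)}\le C\,r$. Let
$\zeta$ be a cut-off function that is supported in $B_1$ and equals one on
$B_{1/2}$, and set $G^2=a^2+\int\zeta^4\,|\nabs\Am|^2$. Since $a$ is small, the
Michael--Simon inequality \cite{MichaelS73} reads
$\|w\|_{L^2}\le C\,\|\nabs w\|_{L^1}$ for functions supported in $B_1$. We
apply it to $\zeta^2|\Am|^2$, and to the second and third powers of
$\zeta^2|\Am|$, and obtain
\[
\int\zeta^4\,|\Am|^4\le C\,a^2\,G^2,\qquad
\|\zeta^2\Am\|_{L^6}^3\le C\,a\,G^2 .
\]
The Codazzi equations and integration by parts give, as in \cite{KuwertS01},
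\[
G^2\le C\int\zeta^4\,|\nabs\varkappa|^2+C\int\zeta^4\,|\Am|^4+C\,a^2 .
\]
Finally, testing \eqref{eq:normal} with $\zeta^4\varkappa$ yields
\[
\int\zeta^4\,|\nabs\varkappa|^2\le C\,a^2+C\int\zeta^4\,|\Am|^4
+C\,a\,\|\vec F\|_{L^2}
+C\,\|\mat\sigma\|_{L^{3/2}}\,\|\zeta^2\Am\|_{L^6}^2 .
\]
Altogether $G^2\le C\,(a^2+r^4)+C\,a^2\,G^2+C\,a^{2/3}\,G^{4/3}$. The constant
in front of $a^2G^2$ is universal. So the claim follows for small $\epsilon_0$
from Young's inequality.
\end{proof}

By \eqref{eq:reg} and Morrey's inequality, every point of
$\Gamma\cap B_{r/4}(\vec y)$ has a neighbourhood that is a graph over a disc of
radius $c\,r$ in its tangent plane, see \cite{Langer85}. After rescaling, these
graphs are bounded in $H^3$, and the oscillation of $\vec\nu$ on each of them
is at most $C\,(a+r^2)$.

A {\em blow-up} at the points $\vec y_n$ and the scales $r_n\to0$ is a varifold
limit of a subsequence of $(\Gamma_n-\vec y_n)/r_n$. By \eqref{eq:noconc} it is
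stationary. Its area ratios, i.e.\ the masses of balls of radius $r$ divided by
$\pi r^2$, are at most two. This follows from \eqref{eq:mono} and
\eqref{eq:noconc}, because $S_1+S_2$ has density at most two. We call the atoms
of mass at least $\epsilon_0$ of the limiting curvature measure {\em
concentration points}. Away from these finitely many points, the convergence is
that of finitely many graphs, in $C^1$ and strongly in $H^2$, to a smooth
minimal surface. The same convergence holds for $\Gamma_n\to S_1+S_2$, away
from the concentration points of $(\Gamma_n)$.

The next lemma is the core of the proof. It says that the tangent planes do not
turn across a neck. We write $r_n\ll s_n$ for $r_n/s_n\to0$, and translate
$\Gamma_n$ so that $\vec y_n=\vec0$.

\begin{lemma} \label{lem:neck}
Let $s_n'\ll s_n\le1$, and assume the following.
\begin{itemize}
\item[\rm(a)] Every blow-up at scales $r_n$ with $s_n'\ll r_n\ll s_n$, along
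any subsequence, is a union of planes through the origin and has no
concentration point other than the origin.
\item[\rm(b)] Near the origin, the limit of $\Gamma_n/s_n$ consists of two
smooth sheets of multiplicity one that pass through the origin, with
transversal tangent planes $T_1$ and $T_2$.
\end{itemize}
Let $\theta>0$. Then, for all large $K$ and all $n\ge n_0(K)$, the part of
$\Gamma_n/(Ks_n')$ in $B_2\setminus B_1$ consists of two graphs, over $T_1$ and
$T_2$, with $C^1$--norms at most $\theta$.
\end{lemma}
\begin{proof}
By (a), there is a $K_0$ such that for large $n$ and all
$r\in I_n=[K_0s_n',s_n/K_0]$ the surface $\Gamma_n/r$ is $C^1$--close, in
$B_8\setminus B_{1/4}$, to planes through the origin, and
Lemma~\ref{lem:reg} applies there. In particular, $|\vec x|$ has no critical
points in this range of radii. So by (b) the surface consists there of two
annuli, and on each dyadic shell both are single-valued graphs. We introduce
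the scale invariant excess and a weight,
\[
e_n(r)=\int_{\Gamma_n\cap(B_{2r}\setminus B_r)}
|\Am|^2+r^{-4}\,|\vec x\cdot\vec\nu|^2,\qquad
w_n(r)=\Bigl(\frac{s_n'}r\Bigr)^{1/2}+\Bigl(\frac r{s_n}\Bigr)^{1/2},
\]
and claim that
\begin{equation} \label{eq:decay}
e_n\le C\,w_n\qquad\text{on } I_n .
\end{equation}

Suppose not, and let $r_n$ maximize $e_n/w_n$ on $I_n$, where the maxima tend
to infinity. Since $e_n$ is bounded, $w_n(r_n)\to0$, which means that
$s_n'\ll r_n\ll s_n$. Set $\eta_n^2=e_n(r_n)$. Then $\eta_n\to0$ by (a), and
for each fixed $\rho>0$ and large $n$ we have
\begin{equation} \label{eq:growth}
r_n\ll\eta_n^2,\qquad
e_n(\rho\,r_n)\le(\rho^{1/2}+\rho^{-1/2})\,\eta_n^2 .
\end{equation}
By Lemma~\ref{lem:reg}, on every fixed shell the normal of each of the two
sheets of $\Gamma_n/r_n$ oscillates by $O(\eta_n)$. We write the $i$-th sheet
as the graph of $\eta_n\,h_{n,i}$ over a plane through the origin that is
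parallel to one of its tangent planes in the unit shell. Identifying this plane
with $\bR^2$, we have
\begin{equation} \label{eq:lin}
\Am=\eta_n\,(\nabla^2h_{n,i}+o(1)),\qquad
\vec x\cdot\vec\nu=\eta_n\,(h_{n,i}-z\cdot\nabla h_{n,i})\,(1+o(1)),
\qquad z\in\bR^2,
\end{equation}
locally in $L^2$. It follows from \eqref{eq:growth} and \eqref{eq:reg} that
$h_{n,i}$ is bounded in $H^3_{\rm loc}(\bR^2\setminus\{0\})$. So
$h_{n,i}\to h_i$ weakly in this space and strongly in $H^2_{\rm loc}$.

We divide \eqref{eq:normal} for $\Gamma_n/r_n$ by $\eta_n$. On each shell,
$\Am=O(\eta_n)$ in $L^3$, $\vec F=O(r_n^2)$ in $L^2$ and $\mat\sigma=O(r_n)$ in
$L^{3/2}$. Hence the right hand side tends to zero in $L^1_{\rm loc}$, and
$\Delta^2h_i=0$ in $\bR^2\setminus\{0\}$. Moreover,
\begin{equation} \label{eq:limgrowth}
\sum_{i=1}^2\int_{\rho<|z|<2\rho}|\nabla^2h_i|^2
+\rho^{-4}\,|h_i-z\cdot\nabla h_i|^2
\quad\begin{cases}\le\rho^{1/2}+\rho^{-1/2}&\text{for all }\rho>0,\\
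=1&\text{for }\rho=1.\end{cases}
\end{equation}
The radial profile of the $k$-th Fourier mode of a biharmonic function is a
combination of $|z|^{\pm k}$ and $|z|^{2\pm k}$, with logarithmic factors where
exponents coincide. A term of degree $j\ne1$ makes the left hand side of
\eqref{eq:limgrowth} grow at least like $\rho^{-2}$ as $\rho\to0$, or like
$\rho^2$ as $\rho\to\infty$. So only terms of degree one occur, and
\[
h_i(z)=(b_i+m_i\log|z|)\cdot z\qquad\text{for some } b_i,\,m_i\in\bR^2 .
\]

It remains to exclude the twists $m_i$. We apply \eqref{eq:pohsmall} with
$r=r_n$ and divide by $\eta_n^2$. The integrand in \eqref{eq:poh} is supported
in the unit shell, and so \eqref{eq:growth} and \eqref{eq:lin} give
\[
0=\sum_{i=1}^2\int_{\bR^2}\Delta h_i\,(h_i-z\cdot\nabla h_i)\,\Delta\chi
-2\,\Delta h_i\,(\nabla^2h_i\,\nabla\chi)\cdot z
+\tfrac12\,(\Delta h_i)^2\,\nabla\chi\cdot z .
\]
With $\rho=|z|$ we have
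\[
\Delta h_i=\frac{2\,m_i\cdot z}{\rho^2},\qquad
\partial_\rho^2h_i=\frac{m_i\cdot z}{\rho^2},\qquad
h_i-z\cdot\nabla h_i=-m_i\cdot z .
\]
The $i$-th integral therefore equals
\[
\pi\,|m_i|^2\int_0^\infty\Bigl(-2\,\Delta\chi-\frac{2\,\chi'}\rho\Bigr)\,
\rho\;{\rm d}\rho=2\pi\,|m_i|^2 .
\]
Both sheets contribute with the same sign, and so $m_1=m_2=0$. Then the $h_i$
are linear, which contradicts the equality in \eqref{eq:limgrowth}. This proves
\eqref{eq:decay}.

By \eqref{eq:decay} and Lemma~\ref{lem:reg}, the normal of each annulus
oscillates by at most $C\,(w_n(r)^{1/2}+r^2)$ on the shell of radius $r$. We
sum over the dyadic shells between $Ks_n'$ and $s_n/K$. The total oscillation
is at most $C\,K^{-1/4}$, with $C$ independent of $K$. At the radius $s_n/K$
the tangent planes are close to $T_1$ and $T_2$ by (b). Since
$|\vec x\cdot\vec\nu|/|\vec x|$ is also small at the radius $Ks_n'$, the lemma
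follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
Assume that \eqref{eq:B} holds along a subsequence. Let $t_n$ be the smallest
radius of a ball that carries curvature $\frac12\epsilon_0$, and let $\vec y_n$
be the centre of such a ball.

Suppose first that $t_n\ge c$. Then $\Am$ is bounded in $L^4$ by
Lemma~\ref{lem:reg}. By \cite{Langer85}, reparameterizations of $\Gamma_n$
converge in $C^1$ to an immersion of the connected manifold $\Sigma$, whose
area measure is that of $S_1+S_2$. For $i=1,2$ consider the set of points of
$\Sigma$ at which this immersion lies on $S_i$ and is tangent to $S_i$. These
two sets are closed, nonempty and cover $\Sigma$, and by transversality they
are disjoint. This is impossible.

Hence $t_n\to0$. The blow-up $M$ at $\vec y_n$ and scale $t_n$ has no
concentration points, by the minimality of $t_n$. It is a smooth, complete,
properly immersed minimal surface of finite total curvature, and it is not
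flat. Its density at infinity is an integer, see \cite{JorgeM83}, and is at
most two. It cannot be one, since then $M$ would be a plane by the monotonicity
formula. So it equals two.

It now follows from \eqref{eq:mono} and \eqref{eq:noconc} that the limit
$\vec y$ of $\vec y_n$ is a point of density two of $S_1+S_2$. Thus
$\vec y\in S_1\cap S_2$, and we let $T_1$, $T_2$ be the planes through the
origin that are parallel to the two tangent planes at $\vec y$. For the same
reason, every blow-up at $\vec y_n$ and scales $r_n$ with $t_n\ll r_n\ll1$ has
area ratio exactly two in all balls about the origin. Every such blow-up is
therefore a cone.

Call such a sequence $r_n$ exceptional if its blow-up has a concentration point
other than the origin. Two exceptional sequences whose ratio tends to zero or
infinity carry curvature in disjoint shells. So by \eqref{eq:bounds}, after
passing to a subsequence, we find scales
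\[
1=s_n^0\gg s_n^1\gg\dots\gg s_n^k=t_n
\]
such that no sequence strictly between two consecutive ones is exceptional. A
blow-up at such an intermediate scale is a minimal cone that is smooth away
from its vertex, i.e.\ a union of planes. So assumption (a) of
Lemma~\ref{lem:neck} holds for each pair of consecutive scales.

Assumption (b) holds for $s_n^0$. If it holds for $s_n^{j-1}$, with the planes
$T_1$ and $T_2$, then Lemma~\ref{lem:neck} shows that the blow-up at scale
$s_n^j$ is asymptotic to $T_1+T_2$ at infinity. For $j<k$ this blow-up is a
cone and hence equals $T_1+T_2$, so that (b) holds for $s_n^j$. By induction,
$M$ consists on large shells of two graphs with small $C^1$--norm over the
transversal planes $T_1$ and $T_2$. These graphs intersect. So $M$ has a point
whose density equals the density at infinity, and by the monotonicity formula
$M$ is a cone. Being smoothly immersed, it is then flat. This contradiction
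proves the theorem.
\end{proof}

\section{Formation of singularities} \label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Suppose that there are $\epsilon_n\to0$ and dissipative solutions
$\Gamma_n(t)$ on $[0,T]$ whose initial surfaces satisfy \eqref{eq:data} with
$\epsilon=\epsilon_n$. Let $D_n(t)=\int_0^t\mathcal D\dt'$. By
\eqref{eq:transport} with $\phi=1$ the area is conserved. So
\eqref{eq:transport} and the Cauchy--Schwarz inequality give
\begin{equation} \label{eq:close}
d(\Gamma_n(t))\le\epsilon_n+C\,\bigl(T\,D_n(t)/\beta\bigr)^{1/2}
\qquad\text{for almost all } t .
\end{equation}

We claim that $D_n(T)\le3\epsilon_n$ for large $n$. Otherwise, since $D_n$ is
continuous, we find along a subsequence times $t_n$ with
$2\epsilon_n<D_n(t_n)<3\epsilon_n$ at which \eqref{eq:energy} and
\eqref{eq:close} hold. Then $d(\Gamma_n(t_n))\to0$ and
$E(\Gamma_n(t_n))<16\pi$. By the Li--Yau inequality \cite{LiY82}, these
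surfaces are embedded, which contradicts Lemma~\ref{lem:cross}.

Hence for large $n$ there are times $t_n\in(0,T)$ at which $\mathcal D\le1$,
and at which \eqref{eq:bal}, \eqref{eq:energy} and \eqref{eq:close} hold. The
surfaces $\Gamma_n(t_n)$ satisfy \eqref{eq:A}. They are balanced by fields with
$\|\vec F_n\|_{L^2}^2\le\beta$ and $\|\mat\tau_n\|_{L^2}^2\le2\mu$. This
contradicts Theorem~\ref{thm:static}.

(ii) The conditions \eqref{eq:data} are clearly open. To satisfy them, orient
the spheres, choose $g+1$ points of $S_1\cap S_2$, and make the following three
modifications in a ball of radius $2\delta$ about each of them.

First write both spheres as graphs over their tangent planes and cut off the
height functions, so that both are flat within distance $\delta$ of the point.
This changes the energy by $O(\delta^2)$.

Next replace the flat disc in $S_1$ by the immersion
$z\mapsto\mat R(\vartheta(|z|))\,z$. Here $z$ lies in the disc, and
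$\mat R(\vartheta)$ is the rotation through the angle $\vartheta$ about the
line in which the two discs meet. The function $\vartheta(\rho)$ vanishes near
$\rho=\delta$. For $\rho\le\delta'=\delta\,e^{-L}$ it equals the angle that
turns the normal of the first disc into minus the normal of the second one. We
can arrange that $|\rho\,\vartheta'|+|\rho^2\vartheta''|\le C/L$. For large $L$
the map is then almost isometric and $|\Am|\le C/(L\,|z|)$, so that it adds at
most $C/L$ to the energy.

We now have two coinciding flat discs of radius $\delta'$ with opposite
orientations. We replace them by the graphs of
$\pm a\,\chi(4z/\delta')\operatorname{arcosh}(|z|/a)$ over
$a\le|z|\le\delta'$. These join smoothly to a catenoidal neck, whose energy
tends to zero as $a\to0$.

The result is a smooth, connected and oriented surface of genus $g$. It
satisfies \eqref{eq:data} if we choose first $\delta$ small, then $L$ large and
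then $a$ small. For $\mu>0$, strong solutions exist for a short time by
Lemma~\ref{lem:local} below. They are dissipative, and so by (i) they cannot
exist beyond the time $T$.
\end{proof}

\begin{remark}
By Lemma~\ref{lem:local}, a maximal strong solution from
Theorem~\ref{thm:main}\,{\rm(ii)} does not converge to an immersion of class
$H^6$ at its final time. Part {\rm(i)} says more. Any continuation up to time
$T$ that obeys \eqref{eq:transport} and \eqref{eq:energy} must, for a set of
times of positive measure, fail to be a balanced connected surface of genus
$g$. For parametric methods such as that of \cite{GarckeN25}, it follows that
an energy estimate cannot guarantee a long-lived limit solution with the
initial topology.
\end{remark}

\appendix
\section{Local existence} \label{sec:app}

\begin{lemma} \label{lem:local}
Let $\beta,\mu>0$. Then every surface of class $H^6$ is the initial value of a
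strong solution of \eqref{eq:model} on some time interval.
\end{lemma}
\begin{proof}
We write the surfaces as normal graphs, with heights $h\in H^6$, over a smooth
surface with normal $\vec\nu_*$ that is close to the initial one. Given
$V\in L^2(\Gamma)$, we seek a tangential field $\vec v$ and a function $q$ such
that $\vec u=V\vec\nu+\vec v$ satisfies
\[
\beta\,\vec v-\Pm\,\nabs\cdot(2\mu\,\mat D_s(\vec u)-q\,\Pm)=\vec0,\qquad
\nabs\cdot\vec u=\text{const},\qquad\int_\Gamma q=0 .
\]
This is a tangential Stokes problem. It has a unique solution by Korn's
inequality and the inf-sup condition, see \cite{JankuhnOR18}. We define
$\mathcal NV=\beta\,V-(2\mu\,\mat D_s(\vec u)-q\,\Pm):\Am$. Then
\[
\langle\mathcal NV,V'\rangle=\beta\,\langle\vec u,\vec u'\rangle
+2\mu\,\langle\mat D_s(\vec u),\mat D_s(\vec u')\rangle ,
\]
where $\langle\cdot,\cdot\rangle$ is the $L^2$--inner product on $\Gamma$. So
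$\mathcal N$ is bounded and self-adjoint on $L^2$, with $\mathcal N\ge\beta$.
By elliptic regularity for the Stokes system, $\mathcal N$ is bounded on $H^2$
and depends smoothly on $h\in H^5$, and its commutators with smooth vector
fields are bounded on $L^2$ and on $H^1$. Hence $\mathcal N$ is also an
isomorphism of $H^2$.

With $p=q+\lambda$ for a constant $\lambda$, the system \eqref{eq:model} is
equivalent to $\mathcal NV+\lambda\,\varkappa=f_\Gamma$,
$\langle V,\varkappa\rangle=0$ and $\mathcal V=V$. Setting
$\omega=\vec\nu\cdot\vec\nu_*>0$, this becomes
\[
h_t=\mathcal G(h)=\omega^{-1}\,\mathcal N^{-1}(f_\Gamma-\lambda\,\varkappa),
\qquad
\lambda=\frac{\langle\mathcal N^{-1}f_\Gamma,\varkappa\rangle}
{\langle\mathcal N^{-1}\varkappa,\varkappa\rangle}.
\]
The denominator is positive, since a closed surface is not minimal. The map
$\mathcal G$ is smooth from an open subset of $H^6$ to $H^2$. Up to an operator
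that is bounded from $H^5$ to $H^2$, its derivative is
$-\mathcal B\mathcal L$, where
\[
\mathcal B=\omega^{-1}\mathcal N^{-1}\omega^{-1},\qquad
\mathcal L=\Delta_s\,\omega^2\,\Delta_s+1 .
\]
The operator $\mathcal B\mathcal L$ is self-adjoint and positive for the inner
product $\langle\mathcal B^{-1}\cdot,\cdot\rangle$, with form domain $H^2$. Its
part in $H^2$ has domain $H^6$. Therefore $-\mathcal B\mathcal L$ generates an
analytic semigroup on $H^2$ with domain $H^6$, and so does its lower order
perturbation $\mathcal G'(h)$. Under these conditions,
\cite[Theorem~8.1.1]{Lunardi95} provides a solution
$h\in C([0,t_0];H^6)\cap C^1([0,t_0];H^2)$ for some $t_0>0$.
\end{proof}

\end{document}
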